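\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide}\parskip=3pt
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{bthm}{Theorem}
\newtheorem{bcor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\AA{{\mathbb A}}
\def\O{{\mathcal O}}
\def\C{{\mathcal C}}
\def\G{{\mathcal G}}
\def\K{{\mathcal K}}
\def\X{{\mathcal X}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Curves with many rational points over function fields]{Sparsity of curves with many rational points \\[5pt] over complex function fields}
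\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the uniformity problem for curves of genus $g\ge 2$ over the function field of a complex curve. We prove that a family of such curves, with at most $s$ places of bad reduction and at least $N$ rational points, has $O_g(1+s/\log N)$ moduli. We also prove that uniruled subvarieties of $M_{g,n}$ have dimension at most $12g$, whatever $n$ is, and that a fibration in curves of genus $g$ on a rationally connected variety has a number of sections bounded in terms of $g$ alone.
\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be a smooth connected complex projective curve, let $K=\CC(B)$, and let $C$ be a smooth projective geometrically connected curve of genus $g\ge2$ over $K$. By the theorems of Manin, Grauert and de Franchis, the set $C(K)$ is finite unless $C$ is \emph{constant}, that is, isomorphic over $K$ to a curve defined over $\CC$ (see \cite{Sa}). The uniformity conjecture predicts that, for nonconstant $C$, its cardinality is bounded in terms of $g$ and $B$ only. This is the geometric form of the statement that Caporaso, Harris and Mazur \cite{CHM} derived over number fields from Lang's conjectures (see also \cite{AV}). It is open already for $B=\PP^1$, and it is false in positive characteristic \cite{CUV}.

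The known unconditional bounds are of two kinds. Some depend on the number $s(C)$ of points of $B$ where $C$ has bad reduction \cite{Ca,He}, and the others on the Mordell-Weil rank of the Jacobian \cite{Bu,DGH,Yu}. Neither kind says how many curves have $N$ points when $N$ is fixed and $s(C)$ is large.

This is the question that we address here. Over $\CC$ one counts curves by their number of moduli, which plays the part of the logarithm of a counting function.

\begin{defn}\label{family}
Let $Z$ be an irreducible complex variety. A {\bf family of curves of genus $g$ over $K$} parametrized by $Z$ is a smooth projective family of connected curves of genus $g$ over an open subset of $B\times Z$ that meets every $B\times\{z\}$. It defines a curve $C_z$ over $K$ for every $z\in Z$. The family is {\bf effective} if each $K$-isomorphism class occurs for at most countably many $z$.

We denote by $\mu_B(s,N)$ the largest dimension of an effective family all of whose members satisfy $s(C_z)\le s$ and $\#C_z(K)\ge N$.
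\end{defn}

The theorem of Parshin and Arakelov \cite{Pa,Ar} gives $\mu_B(s,N)\le s+3g-3$, and for small $N$ the growth in $s$ is indeed linear (Example \ref{hyper}). We are not aware of an earlier bound whose rate of growth tends to zero with $N$. To state ours, set
\[ \sigma(N)=\inf\{\,s(C) : C \text{ is a nonconstant curve of genus $g$ over } \CC(t),\ \#C(\CC(t))\ge N\,\}. \]
One has $2\le\sigma(N)\le\infty$, and the uniformity conjecture over $\CC(t)$ says that $\sigma(N)=\infty$ for large $N$.

\begin{bthm}\label{sparse}
Let $g\ge2$ and $N\ge 2g+3$. For every curve $B$ and every $s\ge0$ we have
\[ \mu_B(s,N)\ \le\ (12g+1)\Big(1+\frac{s}{\sigma(N)-1}\Big)\ \le\ (12g+1)\Big(1+90\,g\log(7g)\,\frac{s}{\log N}\Big). \]
\end{bthm}

Thus, for every $\varepsilon>0$, there is an explicit $N=N(g,\varepsilon)$ with the following property: in an effective family of dimension greater than $\varepsilon s+12g+1$ whose members have at most $s$ places of bad reduction, the very general member has fewer than $N$ rational points. In the language of counting problems, the possible exceptions to uniformity admit an arbitrarily large power saving. Note that the genus of $B$ does not appear.

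The first inequality gives the exact rate of growth, up to a factor depending only on $g$:

\begin{bcor}\label{rate}
Let $g\ge2$ and $N\ge2g+3$. For every curve $B$ we have
\[ \frac{2}{\sigma(N)}\ \le\ \liminf_{s\to\infty}\frac{\mu_B(s,N)}{s}\ \le\ \limsup_{s\to\infty}\frac{\mu_B(s,N)}{s}\ \le\ \frac{12g+1}{\sigma(N)-1}. \]
Moreover, the uniformity conjecture holds in genus $g$ over $\CC(t)$ if and only if there is an $N$ such that $\mu_B(s,N)\le 12g+1$ for all $B$ and all $s$.
\end{bcor}

The curves of a family with $N$ rational points sweep out a subvariety $Y$ of the moduli space $M_{g,N}$. When the family is large, we break its members into many rational curves in $Y$, which have to share the $s$ places of bad reduction. Each rational curve uses up $\dim Y+1$ parameters, so that everything depends on bounding $\dim Y$ independently of $N$. This is done by our second result.

\begin{bthm}\label{uniruled}
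Let $g\ge2$ and $n\ge0$. Every uniruled subvariety of $M_{g,n}$ has dimension at most $12g$.
\end{bthm}

It is known that $M_{g,n}$ itself is of general type for large $n$ \cite{Lo}. More generally, the correlation theorem of \cite{CHM} treats the high fibre powers of any given family of curves, with an exponent that depends on the family. In Theorem \ref{uniruled} one exponent serves for all subvarieties of $M_g$ at once.

We do not prove the uniformity conjecture over $\CC(t)$. We do obtain it, over function fields of any dimension, when the total space is rationally connected:

\begin{bthm}\label{rc}
Let $X$ be a rationally connected complex projective variety, and let $X\dashrightarrow S$ be a dominant rational map whose generic fibre is birational to a smooth projective geometrically connected curve $C$ of genus $g\ge2$ over $\CC(S)$. Then
\[ \#C(\CC(S))\le (7g)^{6000g^4}. \]
\end{bthm}

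Some examples, which show in particular that the bound of Theorem \ref{uniruled} has the right order of magnitude, are collected in Section \ref{examples}.

Our degeneration argument is a form of the bend-and-break of Mori and Miyaoka-Mori \cite{MM}. The fact that $k(\dim Y+1)$ parameters suffice to break off $k$ rational curves is due to Jovanovic, Lehmann and Riedl \cite{JLR}. We include a proof, since we have to follow the places of bad reduction in the limit. The count of sections in Section \ref{heights} is a packing argument of the type introduced by Mumford \cite{Mu}, combined with the inequalities of Xiao \cite{Xi} and Tan \cite{Ta}.

\section{Examples}\label{examples}

Throughout the paper the genus $g\ge2$ is fixed, and varieties are irreducible and defined over $\CC$. We denote by $M^\circ_{g,n}\subseteq M_{g,n}$ the open subset of pointed curves without nontrivial automorphisms, and by $\C\to M^\circ_{g,n}$ the universal curve. A nontrivial automorphism has at most $2g+2$ fixed points, whence $M^\circ_{g,n}=M_{g,n}$ for $n\ge2g+3$. In this range a curve over $K$ with $n$ distinct rational points is the same as a rational map $B\dashrightarrow M_{g,n}$.

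\begin{example}\label{hyper}
Fix distinct numbers $a_1,\dots,a_{2g+3}\in\CC$ and a very ample line bundle $L$ of degree $d$ on $B$. Given general sections $y_1,\dots,y_{2g+3}$ of $L$, let $f(x)$ be the polynomial of degree $2g+2$, with coefficients in $H^0(L^{2})$, such that $f(a_i)=y_i^2$. The curve $y^2=f(x)$ has the $4g+6$ rational points $(a_i,\pm y_i)$. Its discriminant is a section of $L^{8g+4}$, and it has nodal fibres, so that it is nonconstant. The pointed curve determines the ratios $y_i/y_j$. We thus get an effective family of dimension $(2g+3)h^0(L)-1$ with $s\le(8g+4)d$, and therefore $\mu_B(s,4g+6)>s/4$ for large $s$.
\end{example}

\begin{example}\label{basechange}
Let $N\ge2g+3$ be such that $\sigma=\sigma(N)$ is finite. Choose a nonconstant curve $C$ over $\CC(t)$ with $s(C)=\sigma$, together with $N$ of its points, and let $\psi:\PP^1\dashrightarrow M_{g,N}$ be the corresponding nonconstant map. Let $q$ be the genus of $B$ and let $L$ be a line bundle of degree $d\ge 2q+1$. The pairs of sections of $L$ give a family of dimension $2d+1-2q$ of maps $f:B\to\PP^1$ of degree $d$.

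A general $f$ is unramified over the places of bad reduction of $C$. Hence $s(f^*C)=d\sigma$, and $f^*C$ is nonconstant. It has finitely many rational points, so that its isomorphism class determines $\psi\circ f$, and then $f$, up to finitely many choices. It follows that
\[ \mu_B(d\sigma,N)\ge 2d+1-2q. \]
\end{example}

\begin{example}
A general hyperelliptic curve of genus $g$ lies on $\PP^1\times\PP^1$ as a curve of bidegree $(2,g+1)$, and moves in a linear system of dimension $3g+5$. Hence it moves in a pencil through any $3g+4$ of its points. It follows that the hyperelliptic locus in $M_{g,3g+4}$, which has dimension $5g+3$, is uniruled. The optimal bound in Theorem \ref{uniruled} therefore lies between $5g+3$ and $12g$.
\end{example}

\begin{remark}
Theorem \ref{rc} applies, for instance, to all fibrations in curves of genus $g$ on $\PP^n$ or on a Fano manifold, with no restriction on the dimension or on the degree. On the other hand, to replace ``rationally connected'' by ``uniruled'', for nonconstant $C$, one would have to prove the uniformity conjecture over $\CC(t)$. This is seen by multiplying a fibred surface, and its base, by $\PP^1$.
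\end{remark}

\section{Heights and number of sections}\label{heights}

We first gather some classical facts.

\begin{remark}\label{facts}\leavevmode
\begin{itemize}
\item[(i)] A curve $C$ of genus $g$ over $K$ has good reduction at $b\in B$ if and only if its monodromy around $b$ is trivial in the mapping class group. Indeed, if the monodromy is trivial on $H^1$, then $C$ has stable reduction at $b$ \cite{DM}. If the stable fibre is singular, the monodromy is a product of positive Dehn twists along disjoint essential circles, and is therefore nontrivial. The converse is clear.
\item[(ii)] A nonconstant curve $C$ over $\CC(t)$ has $s(C)\ge2$ \cite{Be}.
\item[(iii)] If $\psi:\PP^1\dashrightarrow M^\circ_{g,n}$ is nonconstant, so is the curve $\psi^*\C$. In fact all $\CC(t)$-points of a constant curve of genus $g$ are constant.
\item[(iv)] Given a finite set $\Sigma\subset B$, a point $b\notin\Sigma$ and a complex curve $C_0$ of genus $g$, there are finitely many curves over $K$ with good reduction outside $\Sigma$ and with fibre $C_0$ at $b$. For nonisotrivial curves this is the theorem of Parshin and Arakelov \cite{Pa,Ar}. The isotrivial ones come from homomorphisms $\pi_1(B\setminus\Sigma)\to\Aut(C_0)$.
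\end{itemize}
\end{remark}

In the rest of this section $C$ is a nonconstant curve of genus $g$ over $\CC(t)$, and $X\to\PP^1$ is its relatively minimal smooth model. We let $F$ be a general fibre, and we set
\[ \omega=K_X+2F,\qquad s=s(C),\qquad \delta=c_2(X)-2(2-2g). \]
The class $\omega$ is nef. Each singular fibre contributes at least $1$ to $\delta$ \cite[III.11]{BHPV}. If $\chi$ is the degree of the direct image of $\omega$, we have Noether's formula $12\chi=\omega^2+\delta$ and Xiao's inequality $\omega^2\ge(4-4/g)\chi$ \cite{Xi}. Together they give
\begin{equation}\label{slope}
s\le\delta\le\frac{2g+1}{g-1}\,\omega^2 .
\end{equation}
We identify a point $P\in C(\CC(t))$ with the corresponding section of $X$. Its \emph{height} is
\[ h(P)=\omega\cdot P=-P^2 . \]

\begin{lemma}\label{lower}
Let $P_1,\dots,P_m$ be distinct sections, with $m\ge1$. Then
\[ \sum_{i=1}^m h(P_i)\ \ge\ \frac{m^2}{(8g+4)(m+g-1)}\,s . \]
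In particular every section $P$ satisfies $s\le 4g(2g+1)\,h(P)$.
\end{lemma}
\begin{proof}
Set $h=\sum h(P_i)$ and $A=m\omega-(2g-2)\sum P_i$. Then $A\cdot F=0$, so that $A^2\le0$ by the Hodge index theorem. As $P_i\cdot P_j\ge0$ for $i\ne j$, we get
\[ 0\ge A^2\ge m^2\omega^2-4m(g-1)h-4(g-1)^2h . \]
Hence $m^2\omega^2\le4(g-1)(m+g-1)h$, and we conclude by \eqref{slope}.
\end{proof}

\begin{prop}\label{count}
We have $\#C(\CC(t))\le(7g)^{45gs}$. Hence $\log N\le 45g\log(7g)\,\sigma(N)$ for every $N$.
\end{prop}
\begin{proof}
We may assume that there is a section $P$. Tan's height inequality \cite{Ta} reads
\begin{equation}\label{tan}
h(P)+\omega^2\le(2g-1)(3s-2).
\end{equation}
Let us recall a proof, which makes it clear that isotrivial curves are allowed. Let $\pi:X'\to X$ be a log resolution of the union of $P$ and the singular fibres, and let $D'$ be the reduced preimage of this union. The Euler number of $X'\setminus D'$ is $(2g-1)(s-2)\ge0$, and $K_{X'}+D'\ge\pi^*(K_X+P)$. The logarithmic Miyaoka inequality \cite{Mi} then gives
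\[ \vol(K_X+P)\le\vol(K_{X'}+D')\le3(2g-1)(s-2). \]
On the other hand $K_X+P=(\omega+P)-2F$ is a difference of nef classes. By \cite[Thm.~2.2.15]{La} its volume is at least
\[ (\omega+P)^2-4(\omega+P)\cdot F=\omega^2+h(P)-4(2g-1). \]
This proves \eqref{tan}.

Now consider $E=F^\perp/\mathbb RF$, where $F^\perp\subset\NS(X)\otimes\mathbb R$, with the Euclidean norm $\|v\|^2=-v^2$. Since $X\to\PP^1$ has a section, we have $b_1(X)\le2g$, whence $b_2(X)\le\delta+2$. By \eqref{slope} and \eqref{tan},
\[ \dim E\le\delta\le5\omega^2\le30gs . \]
To a section $P$ we attach the vector $v_P=P-\omega/(2g-2)\in E$. By \eqref{tan},
\[ \|v_P\|^2\le\frac{g}{g-1}\,h(P)\le R^2:=6(2g-1)s . \]
For $P\ne Q$, Lemma \ref{lower} gives
\[ \|v_P-v_Q\|^2\ge h(P)+h(Q)\ge r^2:=\frac{s}{2g(2g+1)} . \]
The open balls of radius $r/2$ around the points $v_P$ are disjoint and lie in a ball of radius $R+r/2$. Hence there are at most $(1+2R/r)^{\dim E}$ sections. As $(R/r)^2<48g^3$, we have $1+2R/r\le(7g)^{3/2}$, and we are done.
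\end{proof}

\section{Rational curves and large families}\label{curves}

We first show that a large family of curves over $K$ produces curves over $\CC(t)$ with few places of bad reduction.

\begin{prop}\label{break}
Let $Y\subseteq M^\circ_{g,n}$ be a locally closed subvariety of dimension $y$. Let $Z$ be a variety, let $U\subseteq B\times Z$ be an open subset that meets every $B\times\{z\}$, and let $\Phi:U\to Y$ be a morphism. Denote by $\Phi_z:B\dashrightarrow Y$ the induced maps. Let $k\ge1$, and suppose that:
\begin{itemize}
\item[(i)] each map $B\dashrightarrow Y$ is equal to $\Phi_z$ for at most countably many $z$;
\item[(ii)] $s(\Phi_z^*\C)\le s$ for every $z\in Z$;
\item[(iii)] $\dim Z\ge k(y+1)$.
\end{itemize}
Let $(b_1,z_0),\dots,(b_k,z_0)$ be distinct points of $U$. Then there are nonconstant rational maps $\psi_1,\dots,\psi_k:\PP^1\dashrightarrow Y$ such that the image of $\psi_i$ contains $p_i=\Phi(b_i,z_0)$, and
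\begin{equation}\label{share}
\sum_{i=1}^k\big(s(\psi_i^*\C)-1\big)\le s .
\end{equation}
\end{prop}
\begin{proof}
Choose a compactification $\overline Y\subseteq\PP^r$ of $Y$, and coordinates $x_1,\dots,x_r$ on an affine chart of $\PP^r$ that contains all the $p_i$. Let $Z'$ be an irreducible component through $z_0$ of
\[ \{z\in Z : (b_i,z)\in U \text{ and } \Phi(b_i,z)=p_i \text{ for all } i\}. \]
By (iii) we have $\dim Z'\ge k$.

We begin by constructing a degeneration. After shrinking $Z'$, we can assume that it is smooth and that $z\mapsto\Phi_z$ is a morphism $Z'\to\Hom(B,\PP^r)$. This morphism is quasi-finite by (i), so that its differential is injective at a general $z\in Z'$. Hence the differentials at $z$ of the functions $x_l(\Phi(u,\cdot))$, where $1\le l\le r$ and $u$ varies in a dense open subset of $B$, span $T_z^*Z'$. Choosing $k$ independent ones, we find indices $l_1,\dots,l_k$ such that the map
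\[ Z'\times B^k\dashrightarrow B^k\times\AA^k,\qquad (z,u_1,\dots,u_k)\mapsto\Big((u_i)_i,\ \big(x_{l_i}(\Phi(u_i,z))\big)_i\Big) \]
is dominant. Pick numbers $c_i\ne x_{l_i}(p_i)$. The point $((b_i)_i,(c_i)_i)$ is in the closure of the image. Therefore there are a smooth curve $\Delta$, a point $0\in\Delta$ with local coordinate $\tau$, and morphisms $z(\tau)\in Z'$ and $u_i(\tau)\in B$ defined on $\Delta\setminus\{0\}$, such that
\begin{equation}\label{limit}
u_i(\tau)\to b_i\quad\text{and}\quad x_{l_i}\big(\Phi(u_i(\tau),z(\tau))\big)\to c_i\qquad\text{as }\tau\to0 .
\end{equation}

Let $S\to B\times\Delta$ be a sequence of blow-ups that resolves the rational map $(b,\tau)\mapsto\Phi(b,z(\tau))$ into a morphism $\Psi:S\to\overline Y$. Let $T_i\subset S$ be the fibre over $(b_i,0)$. As $\Phi(b_i,z(\tau))=p_i$, we have $p_i\in\Psi(T_i)$. By \eqref{limit}, $\Psi(T_i)$ also contains a point different from $p_i$. Since $T_i$ is connected, it has an irreducible component $R_i$ such that $\Psi(R_i)$ is a curve through $p_i$.

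Next we parametrize this curve by a rescaling. Fix $i$, and let $t$ be a local coordinate on $B$ centred at $b_i$. Near a general point of $R_i$ there are analytic coordinates $(\xi,\theta)$ on $S$ such that $R_i=\{\theta=0\}$ and $\tau=\theta^e$ for some $e\ge1$. Write $t=\sum_{j\ge1}\gamma_j(\xi)\theta^j$. The functions $\gamma_j$ are not all constant, because $S\to B\times\Delta$ is birational. Let $\nu$ be the least index such that $\gamma_\nu$ is nonconstant, and set
\[ a(\theta)=\sum_{j<\nu}\gamma_j\theta^j,\qquad \Lambda(w,\theta)=\Phi\big(a(\theta)+\theta^\nu w,\ z(\theta^e)\big). \]
The homogeneous coordinates of $\Lambda$ are power series in $\theta$ whose coefficients are polynomials in $w$. They converge when $w$ lies in a given compact set and $\theta$ is small. Dividing them by the largest possible power of $\theta$ and setting $\theta=0$, we get a morphism $\psi_i:\PP^1\to\overline Y$. Moreover $\Lambda$ is holomorphic, with $\Lambda(w,0)=\psi_i(w)$, at all but finitely many points of $\CC\times\{0\}$. On $S$ we have $(t-a(\theta))/\theta^\nu=\gamma_\nu(\xi)+O(\theta)$, whence $\psi_i(\gamma_\nu(\xi))=\Psi(\xi,0)$. Thus $\psi_i(\PP^1)=\Psi(R_i)$, so that $\psi_i$ is nonconstant and its image contains $p_i\in Y$.

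It remains to prove \eqref{share}. Let $w_1,\dots,w_{s_i}$ be the points of $\CC$ where $\psi_i^*\C$ has bad reduction, so that $s_i\ge s(\psi_i^*\C)-1$. Choose small disjoint closed discs $D_1,\dots,D_{s_i}$ around them, in such a way that $\Lambda$ is holomorphic along $\partial D_j\times\{0\}$, with values in $Y$. By Remark \ref{facts}(i), the monodromy of $\C$ along the loop $\psi_i(\partial D_j)$ is nontrivial. For small $\theta\ne0$ this loop is homotopic in $Y$ to $\Lambda(\partial D_j,\theta)$. Hence $\Phi_{z(\theta^e)}^*\C$ has nontrivial monodromy along the boundary of the disc $a(\theta)+\theta^\nu D_j\subset B$, and must have bad reduction somewhere in that disc.

These $s_i$ discs are disjoint and shrink to $b_i$ as $\theta\to0$. The points $b_i$ being distinct, we conclude that, for small $\tau\ne0$, the curve $\Phi_{z(\tau)}^*\C$ has at least $\sum_i s_i$ places of bad reduction. Now \eqref{share} follows by (ii).
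\end{proof}

Now we go in the opposite direction. We show that if a curve over $\CC(t)$ deforms in such a way that some of its points move freely, then it belongs to a family whose dimension is at least the sum of their heights.

\begin{prop}\label{free}
Let $Y_0\subseteq M^\circ_{g,n}$ be a locally closed subvariety of dimension $y$, and let $\C^m\to Y_0$ be the $m$-th fibre power of the universal curve, with $m\ge1$. Suppose that $\C^m$ is uniruled. Then there are a nonconstant curve $C$ over $\CC(t)$, distinct points $P_1,\dots,P_m\in C(\CC(t))$, and a variety $H$ parametrizing nonconstant maps $\psi':\PP^1\dashrightarrow Y_0$, each of them finitely many times, such that:
\begin{itemize}
\item[(a)] $s(\psi'^*\C)=s(C)$ for every $\psi'$ in $H$;
\item[(b)] $\dim H\ge y+\sum_{i=1}^m h(P_i)$.
\end{itemize}
\end{prop}
\begin{proof}
By hypothesis there are a smooth variety $W$ and a dominant rational map
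\[ \varphi=(\psi;P_1,\dots,P_m):\PP^1\times W\dashrightarrow\C^m \]
that is nonconstant on $\PP^1\times\{w\}$ for general $w$. Here $\psi$ is the composition with the projection to $Y_0$. The fibres of $\C^m\to Y_0$ contain no rational curves, whence $\psi_w=\psi(\cdot,w)$ is nonconstant too. Replacing $W$ with $W\times\PGL_2$, we can assume that the partial differential of $\varphi$ along $W$ is surjective at a general point.

Choose a smooth projective model $Y$ of $Y_0$ such that $\psi$ sends no prime divisor of $\PP^1\times W$ to a subvariety of codimension at least $2$ in $Y$. To see that this is possible, start with any model. There are finitely many such divisors, since they do not meet the open set where $\psi$ is smooth. Their valuations restrict to multiples of divisorial valuations of $\CC(Y)$, and these become divisors after finitely many blow-ups \cite[Lemma 2.45]{KM}. Let $D\subset Y$ be a reduced divisor such that $Y\setminus D$ is identified with an open subset of $Y_0$.

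Fix a general $w\in W$. Let $C=\psi_w^*\C$, which is nonconstant by Remark \ref{facts}(iii), and let $X\to\PP^1$ be its relatively minimal model. The $P_i$ give distinct sections of $X$, whose normal bundles $N_i$ have degree $-h(P_i)$. Write
\[ \psi_w^*D=\sum_{j=1}^J a_jt_j \]
with distinct points $t_j$. By the choice of $Y$ and the generality of $w$, the following holds near $(t_j,w)$. We have $\psi^*D=a_j\Gamma_j$, where $\Gamma_j$ is a smooth hypersurface transversal to $\PP^1\times\{w\}$; the point $\psi(t_j,w)$ is general on a component of $D$; and $\Gamma_j\to D$ is a submersion.

Let $\K$ and $\G$ be the kernel and the image of the partial differential
\[ d\psi:T_wW\otimes\O_{\PP^1}\to\psi_w^*T_Y . \]
The sheaf $\G$ has rank $y$. Away from the points $t_j$, the differentials of the $P_i$ send $\K$ to vertical tangent vectors, and define a map
\[ \alpha:\K\dashrightarrow\bigoplus_{i=1}^mN_i , \]
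which is generically surjective by our assumption on $\varphi$.

We claim that $\alpha$ is regular at each $t_j$. Let $x$ be a local equation of $D$ at $\psi(t_j,w)$. Let $\widetilde Y$ be the local cover of $Y$ defined by $\zeta^{a_j}=x$, and let $\widetilde D=\{\zeta=0\}$. Near $(t_j,w)$ the function $x\circ\psi$ is the $a_j$-th power of a local equation of $\Gamma_j$. Hence $\psi$ lifts locally to a map $\widetilde\psi$ to $\widetilde Y$, and the arc $\widetilde\psi_w$ is transversal to $\widetilde D$.

Extend the pull-back of $\C$ to a projective morphism $\pi:\X\to\widetilde Y$ with $\X$ smooth. Only finitely many covers $\widetilde Y$ occur, so that we may choose $\X$ before $w$. We stratify $\pi^{-1}(\widetilde D)$ by smooth subvarieties and apply generic smoothness. This shows that, at all points of $\X$ over a general point of $\widetilde D$, the image of $d\pi$ contains the tangent space to $\widetilde D$. Therefore $\widetilde\psi_w$ is transversal to $\pi$, and the pull-back $X'$ of $\X$ by $\widetilde\psi_w$ is a smooth surface, proper over a disc around $t_j$. Being a model of $C$, it has a bimeromorphic morphism to $X$ over that disc.

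As $\pi$ is proper, $P_i$ lifts to a map to $\X$, over $\widetilde\psi$, that is holomorphic at the general point of $\Gamma_j$, hence at $(t_j,w)$. Now let $v$ be a section of $\K$ near $t_j$. Since $\widetilde Y\to Y$ is \'etale outside $\widetilde D$, we have $d\widetilde\psi(v)=0$ outside $t_j$, and therefore everywhere. Thus $dP_i(v)$ is a holomorphic vector field along $P_i$ that is killed by $d\pi$, that is, a vertical vector field of $X'$ along $P_i$. Its image in $X$ is a holomorphic section of $N_i$. This proves the claim.

The kernel of $\alpha$ is a subsheaf of a trivial bundle, so that it has degree at most $0$. The image of $\alpha$ has full rank in $\bigoplus N_i$, so that it has degree at most $-\sum h(P_i)$. Hence
\[ \deg\G=-\deg\K\ge\sum_i h(P_i). \]
On the other hand, for $v\in T_wW$ the function $dx(d\psi(v))$ vanishes at $t_j$ to order at least $a_j-1$, again because $x\circ\psi$ is the $a_j$-th power of an equation of $\Gamma_j$. The colength of $\G$ in $\psi_w^*T_Y$ is then at least $\sum(a_j-1)$, and we get
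\begin{equation}\label{degree}
\deg\psi_w^*T_Y-\sum_{j}(a_j-1)\ \ge\ \sum_i h(P_i).
\end{equation}

Finally we deform $\psi_w$, keeping its orders of contact with $D$. Every component of $\Hom(\PP^1,Y)$ through $\psi_w$ has dimension at least $y+\deg\psi_w^*T_Y$ \cite[II.1.2]{Ko}. Consider the tuples $(\psi',t'_1,\dots,t'_J)$, where $\psi'$ lies in one fixed such component and $\psi'(\PP^1)\not\subset D$, the points $t_j'$ are distinct, and
\[ \psi'^*D\ge\sum_j a_jt_j' . \]
The last condition is locally given by $\sum a_j$ equations. Let $H$ be an irreducible component, through $(\psi_w,t_1,\dots,t_J)$, of the space of these tuples. Then
\[ \dim H\ge y+\deg\psi_w^*T_Y+J-\sum_j a_j , \]
and (b) follows by \eqref{degree}.

Comparing degrees we see that $\psi'^*D=\sum a_jt'_j$ on $H$, so that $\psi'$ determines the $t_j'$ up to order. The curve $\psi'^*\C$ has good reduction outside the $t'_j$. The conjugacy class of its monodromy around $t'_j$ is locally constant on $H$, hence constant. By Remark \ref{facts}(i) this gives (a).
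\end{proof}

\begin{cor}\label{powers}
In the situation of Proposition \ref{free} we have $m\le9g+2$.
\end{cor}
\begin{proof}
Let $s=s(C)$, and fix a general point $b\in\PP^1$. To a general $\psi'$ in $H$ associate the point $\psi'(b)\in Y_0$ and the $s$ places of bad reduction of $\psi'^*\C$. By Remark \ref{facts}(iv), these data leave finitely many possibilities for the curve $\psi'^*\C$. This curve is nonconstant, so that it has finitely many rational points, and there are finitely many possibilities for $\psi'$. Hence $\dim H\le y+s$.

Then Proposition \ref{free}(b) gives $\sum h(P_i)\le s$. As $s>0$, Lemma \ref{lower} yields
\[ m^2-(8g+4)(m+g-1)\le0 . \]
The left-hand side is equal to $(g-1)^2>0$ for $m=9g+3$, and it is increasing from there on.
\end{proof}

\section{Proof of main results}

We start with Theorem \ref{uniruled}, which is used in the other proofs.

\subsection{Proof of Theorem \ref{uniruled}}
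\begin{proof}
Let $Y\subseteq M_{g,n}$ be uniruled, let $S$ be the closure of its image in $M_g$, and let $e=\dim Y-\dim S$. We may assume that $e\ge2$. Adding the marked points one at a time, the dimension of the image of $Y$ goes up by $0$ or $1$ at each step. Keep the $e$ points at which it goes up, and forget the others. The resulting map $Y\to M_{g,e}$ is generically finite onto its image.

The image of $Y$ in $M_{g,1}$ given by the first of these points has dimension $\dim S+1$. At its general point the marked point is general on its curve, and so it has trivial stabilizer. Hence this image has a dense open subset $Y_0\subseteq M^\circ_{g,1}$. The remaining $e-1$ points define a generically finite map $Y\dashrightarrow\C^{e-1}$ to the fibre power over $Y_0$. This map is dominant, since both varieties have dimension $\dim S+e$. Therefore $\C^{e-1}$ is uniruled, and Corollary \ref{powers} gives $e\le9g+3$. Thus $\dim Y\le(3g-3)+(9g+3)=12g$.
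\end{proof}

\subsection{Proof of Theorem \ref{sparse}}
\begin{proof}
Let $Z$ parametrize an effective family with $s(C_z)\le s$ and $\#C_z(K)\ge N$ for all $z$. We may assume that $\dim Z\ge12g+2$.

By the theory of Hilbert schemes, the $N$-tuples of distinct rational points of the curves $C_z$ are parametrized by countably many varieties over $Z$. Since $\CC$ is uncountable, one of them dominates $Z$. We can therefore replace $Z$ with a variety of the same dimension, quasi-finite over it, and assume that the family has $N$ distinct sections. After shrinking, these define morphisms
\[ \Phi^{(n)}:U\to M_{g,n},\qquad 2g+3\le n\le N, \]
on an open subset $U\subseteq B\times Z$ that meets every $B\times\{z\}$. The map $\Phi^{(n)}_z$ determines $C_z$, so that conditions (i) and (ii) of Proposition \ref{break} hold for every $n$. Let $Y_n$ be the closure of the image of $\Phi^{(n)}$.

We claim that $\dim Y_N\le12g$. We have $\dim Y_{2g+3}\le5g$ and $\dim Y_{n+1}\le\dim Y_n+1$. If the claim fails, there is thus an $n$ with $\dim Y_n=12g+1$. Proposition \ref{break}, with $k=1$, gives a rational curve through the general point of $Y_n$. Hence $Y_n$ is uniruled, contradicting Theorem \ref{uniruled}.

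Now we apply Proposition \ref{break} to $Y_N$, with $k=\lfloor\dim Z/(12g+1)\rfloor$. The curves $\psi_i^*\C$ have $N$ distinct rational points, and they are nonconstant by Remark \ref{facts}(iii). Hence $s(\psi_i^*\C)\ge\sigma(N)$, and \eqref{share} gives $k(\sigma(N)-1)\le s$. As $\dim Z<(12g+1)(k+1)$, the first inequality follows.

As for the second one, by Remark \ref{facts}(ii) and Proposition \ref{count} we have
\[ \sigma(N)-1\ \ge\ \frac{\sigma(N)}2\ \ge\ \frac{\log N}{90g\log(7g)} . \qedhere \]
\end{proof}

\subsection{Proof of Corollary \ref{rate}}
\begin{proof}
The upper bound follows by Theorem \ref{sparse}. The lower bound is trivial if $\sigma(N)=\infty$. Otherwise it follows by Example \ref{basechange}, since $\mu_B(s,N)$ is nondecreasing in $s$.

If $\sigma(N)=\infty$, Theorem \ref{sparse} gives $\mu_B(s,N)\le12g+1$ for all $B$ and $s$. If instead $\sigma(N)$ is finite for every $N$, the lower bound shows that $\mu_B(s,N)$ is unbounded in $s$ for every $N$.
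\end{proof}

\subsection{Proof of Theorem \ref{rc}}
\begin{proof}
Suppose that $C$ has $N\ge2g+3$ distinct rational points. They define a dominant rational map from $S$ to a subvariety $Y_0\subseteq M_{g,N}$, of dimension $y$ say, and $X$ dominates the total space $\C^1$ of the universal curve over $Y_0$. Hence $\C^1$ and $Y_0$ have rationally connected projective models. In particular $\C^1$ is uniruled, so that $y>0$ and $Y_0$ is uniruled as well. By Theorem \ref{uniruled} we have $y\le12g$.

We apply Proposition \ref{free} with $m=1$. Let $s$ be the number of places of bad reduction of the resulting curve over $\CC(t)$, and let $h=h(P_1)$. By Lemma \ref{lower} we have $0<s\le4g(2g+1)h$. The family $H$ satisfies the hypotheses of Proposition \ref{break}, with $B=\PP^1$ and
\[ k=\Big\lfloor\frac{y+h}{y+1}\Big\rfloor\ \ge\ \frac{h}{12g+1} . \]
As in the proof of Theorem \ref{sparse} we get $k(\sigma(N)-1)\le s$, whence
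\[ \sigma(N)\le1+4g(2g+1)(12g+1)\le126g^3 . \]
By Proposition \ref{count} we conclude that $N\le(7g)^{45\cdot126g^4}\le(7g)^{6000g^4}$.
\end{proof}

\frenchspacing
\begin{thebibliography}{99}

\bibitem{AV} D. Abramovich and J. F. Voloch, \emph{Lang's conjectures, fibered powers, and uniformity}, New York J. Math. 2 (1996), 20--34.

\bibitem{Ar} S. Ju. Arakelov, \emph{Families of algebraic curves with fixed degeneracies}, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971), 1269--1293.

\bibitem{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{Be} A. Beauville, \emph{Le nombre minimum de fibres singuli\`eres d'une courbe stable sur $\PP^1$}, Ast\'erisque 86 (1981), 97--108.

\bibitem{Bu} A. Buium, \emph{Effective bound for the geometric Lang conjecture}, Duke Math. J. 71 (1993), 475--499.

\bibitem{Ca} L. Caporaso, \emph{On certain uniformity properties of curves over function fields}, Compositio Math. 130 (2002), 1--19.

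\bibitem{CHM} L. Caporaso, J. Harris and B. Mazur, \emph{Uniformity of rational points}, J. Amer. Math. Soc. 10 (1997), 1--35.

\bibitem{CUV} R. Concei\c c\~ao, D. Ulmer and J. F. Voloch, \emph{Unboundedness of the number of rational points on curves over function fields}, New York J. Math. 18 (2012), 291--293.

\bibitem{DM} P. Deligne and D. Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES 36 (1969), 75--109.

\bibitem{DGH} V. Dimitrov, Z. Gao and P. Habegger, \emph{Uniformity in Mordell-Lang for curves}, Ann. of Math. 194 (2021), 237--298.

\bibitem{He} G. Heier, \emph{Uniformly effective Shafarevich conjecture on families of hyperbolic curves over a curve with prescribed degeneracy locus}, J. Math. Pures Appl. 83 (2004), 845--867.

\bibitem{JLR} E. Jovanovic, B. Lehmann and E. Riedl, \emph{Optimal bounds in bend-and-break}, preprint, 2025.

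\bibitem{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{Lo} A. Logan, \emph{The Kodaira dimension of moduli spaces of curves with marked points}, Amer. J. Math. 125 (2003), 105--138.

\bibitem{Mi} Y. Miyaoka, \emph{The maximal number of quotient singularities on surfaces with given numerical invariants}, Math. Ann. 268 (1984), 159--171.

\bibitem{MM} Y. Miyaoka and S. Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. 124 (1986), 65--69.

\bibitem{Mu} D. Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. 87 (1965), 1007--1016.

\bibitem{Pa} A. N. Parshin, \emph{Algebraic curves over function fields I}, Izv. Akad. Nauk SSSR Ser. Mat. 32 (1968), 1191--1219.

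\bibitem{Sa} P. Samuel, \emph{Compl\'ements \`a un article de Hans Grauert sur la conjecture de Mordell}, Publ. Math. IH\'ES 29 (1966), 55--62.

\bibitem{Ta} S.-L. Tan, \emph{Height inequality of algebraic points on curves over functional fields}, J. Reine Angew. Math. 461 (1995), 123--135.

\bibitem{Xi} G. Xiao, \emph{Fibered algebraic surfaces with low slope}, Math. Ann. 276 (1987), 449--466.

\bibitem{Yu} X. Yuan, \emph{Arithmetic bigness and a uniform Bogomolov-type result}, arXiv:2108.05625.

\end{thebibliography}

\end{document}
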